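\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\et}{\textup{\'et}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}

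\title[Higher $K$-Theory of Stein Spaces]
{The Oka Principle for the Higher Algebraic $K$-Theory of Stein Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the algebraic $K$-theory with finite coefficients of the ring of
holomorphic functions on a finite dimensional Stein space agrees in all positive
degrees with the topological $K$-theory of the space. Consequently, in a stable
range, the discrete group of holomorphic automorphisms of a vector bundle has the
same homology with finite coefficients as the classifying space of the
topological gauge group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a Stein space, always assumed reduced and finite dimensional, and let
$\O(X)$ be its ring of holomorphic functions. We forget the topology of this ring
and form Quillen's groups $K_i(\O(X))$. The group $K_0$ classifies holomorphic
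vector bundles stably. The group $K_1$ contains the obstruction to writing a
holomorphic matrix, after stabilization, as a product of elementary matrices. The
group $K_2$ consists of the relations among elementary matrices modulo the
Steinberg relations.

A finitely generated projective $\O(X)$-module defines a topological vector
bundle on $X$. This gives a natural map of spectra
\[
c: K(\O(X))\longrightarrow \KU^X ,
\]
where the homotopy groups of the target are the topological $K$-groups
$\KU^{-i}(X)$. The example $K_1(\C)=\C^*$ shows that $c$ is not an equivalence.
The appropriate question is whether it becomes one with finite coefficients. We
answer it in every degree.

\begin{Thm}\label{main}
Let $X$ be a finite dimensional reduced Stein space. Then
\[
c: K_i(\O(X);\Z/m)\longrightarrow \KU^{-i}(X;\Z/m)
\]
is an isomorphism for all $i\ge 1$ and all $m\ge 1$.
\end{Thm}

The comparison for $K_0$ is Grauert's Oka principle \cite{Gra58}, together with
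Forster's results on Stein modules \cite{For67}. The comparison for $K_1$ is the
stable form of the Vaserstein problem posed by Gromov \cite{Gro89}. It was solved
by Ivarsson and Kutzschebauch \cite{IK12}, who factorized null-homotopic
holomorphic maps $X\to \mathrm{SL}_n(\C)$ into elementary matrices.
Ioni\c t\u a and Kutzschebauch \cite{IoK23} obtained a unipotent factorization
for automorphisms of rank $2$ bundles, and further developments are surveyed in
\cite{HK25}. Such results provide generators for groups of holomorphic
automorphisms. Theorem \ref{main} concerns, stably, the relations and all higher
relations. Its case $i=1$ follows from \cite{Gra58,For67,IK12} and is the
starting point of our induction. To our knowledge the cases $i\ge2$ were open,
even for the rings of entire functions of several variables.

For a point, the theorem is due to Suslin \cite{Sus84}. The analogue for
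commutative Banach algebras was proved by Fischer \cite{Fis90} and Prasolov
\cite{Pra84}. In a Banach algebra a homotopy can be cut into finitely many
uniformly small steps. This fails in $\O(X)$, which is already the source of the
difficulty for $K_1$. For locally convex algebras there are comparison theorems
after tensoring with an operator ideal \cite{CT08}, but this changes the
algebraic $K$-groups.

The closest recent work concerns other invariants of $\O(X)$. Benoist and
Hotchkiss \cite{BH26} computed its Brauer group, and Benoist \cite{Ben26} proved
that its \'etale cohomology with finite coefficients is the singular cohomology
of $X$. See also Aoki's Oka principle for \'etale Chow groups \cite{Aok26}. We
use Benoist's theorem, which we quote from a preprint, for $X=\C^N$. \'Etale
cohomology does not determine $K$-theory in low degrees, and the analogue of
Theorem \ref{main} for smooth affine varieties is false. Most of our work goes
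into the classes that \'etale cohomology cannot see.

The proof has three steps. First, gluing two copies of $\C^N$ along an embedded
copy of $X$ produces a Stein model of the suspension of $X$. By excision this
reduces the theorem to $X=\C^N$.

Second, the theorems of Gabber, Rost--Voevodsky and Benoist show that a reduced
class in $K_i(\O(\C^N);\Z/m)$ is the holomorphic pullback of a class on a smooth
affine variety which is supported in codimension two. These two steps are
carried out in Section \ref{sec:comparison}.

Third, we prove in Section \ref{sec:vanishing} that every such pullback
vanishes, even with integral coefficients. As in Quillen's proof of Gersten's
conjecture \cite{Qui73}, we make the support a principal divisor in a space which
retracts onto it and is finite over the ambient manifold. Quillen's construction
is local. Ours has to be global on $\C^N$, with uniformly bounded multiplicities,
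because $\O(\C^N)$ is not noetherian. It occupies Sections \ref{sec:oscillating}
and \ref{sec:extension}.

We close with two consequences. The first is integral. A tilde denotes the kernel
of restriction to a base point.

\begin{Cor}\label{integral}
Let $X$ be a connected Stein space and $i\ge1$.
\begin{enumerate}
\item The map $K_i(\O(X))\to \KU^{-i}(X)$ has divisible kernel and torsion free
cokernel.
\item $K_2(\O(X))$ is the direct sum of $\widetilde{\KU}{}^0(X)$ and a divisible
group.
\item If $X$ is contractible, then $K_i(\O(X))$ is the direct sum of $K_i(\C)$
and a $\Q$-vector space.
\end{enumerate}
\end{Cor}

For a holomorphic vector bundle $E\to X$ of rank $r$, let $\Aut(E)$ be the
\emph{discrete} group of its holomorphic automorphisms. The classifying space of
the topological group of continuous automorphisms is the component
$\Map_E(X,BU(r))$ of the mapping space. The second consequence is a stable
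Friedlander--Milnor theorem for these groups.

\begin{Cor}\label{homology}
Let $X$ be a connected Stein space of dimension $d$ and let $E\to X$ be a
holomorphic vector bundle of rank $r\ge 2j+d+2$. Then for all $m\geq 1$ the
natural map
\[
H_j(\Aut(E);\Z/m)\longrightarrow H_j(\Map_E(X,BU(r));\Z/m)
\]
is an isomorphism.
\end{Cor}

\section{Preliminaries}

Rings are commutative, varieties are complex, and $\C[Y]$ is the coordinate ring
of an affine variety $Y$. We write $K(A)$ for the connective $K$-theory spectrum
and $K_i(A;\Z/m)=\pi_i(K(A)/m)$. These groups commute with filtered colimits.
There are exact sequences
\begin{equation}\label{uct}
0\to K_i(A)/m\to K_i(A;\Z/m)\to K_{i-1}(A)[m]\to0,
\end{equation}
and similarly for $\KU$. The following facts are from \cite{Qui73} and hold with
or without coefficients.

\begin{itemize}
\item \emph{Resolution.} The exact category $\HH(A)$ of modules with a finite
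resolution by finitely generated projective modules has $K$-theory $K(A)$.
\item \emph{Additivity.} A short exact sequence $0\to F'\to F\to F''\to0$ of
exact functors gives $F_*=F'_*+F''_*$.
\item \emph{Localization and homotopy invariance.} Let $Y$ be smooth and
$Z\subset Y$ closed and reduced. A class vanishing on $Y\setminus Z$ comes from
the $K$-theory of coherent sheaves on $Z$. Moreover
$K(Y)\simeq K(Y\times\mathbb A^1)$.
\end{itemize}

We now list the deeper results that we use.

\begin{Thm}[\cite{Gra58,For67,IK12}]\label{low}
For a Stein space $X$, the map $c$ identifies $K_0(\O(X))$ with the group of
classes of bounded rank in $\KU^0(X)$, and $SK_1(\O(X))$ with $[X,SU]$.
\end{Thm}

\begin{Thm}[Suslin \cite{Sus84}]\label{suslin}
Theorem \ref{main} holds when $X$ is a point.
\end{Thm}

\begin{Thm}[Gabber \cite{Gab92,Gab94}]\label{gabber}
Let $(P,I)$ be a henselian pair, with $P$ a $\C$-algebra. Then $P\to P/I$
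induces isomorphisms on $K_i(-;\Z/m)$ and on $H^i_{\et}(-,\Z/m)$ for all
$i\ge0$.
\end{Thm}

\begin{Thm}[Weibel \cite{Wei81,Wei89}]\label{weibel}
For a surjection $P\to A$ of $\C$-algebras, the map from $K(P\times_AP)$ to the
homotopy pullback $K(P)\times_{K(A)}K(P)$ is an isomorphism on
$\pi_i(-;\Z/m)$ for $i\ge1$.
\end{Thm}

\begin{Thm}[\cite{FS02,Lev08,Voe02,Voe11}]\label{motivic}
There is a tower of spectra
$\cdots\to F^{1}(Y)\to F^0(Y)=K(Y)/m$, contravariant in the smooth variety $Y$,
with natural exact sequences
\[
\pi_iF^{j+1}(Y)\to\pi_iF^j(Y)\to H^{2j-i}(Y,\Z/m(j))
\]
and with $\pi_iF^j(Y)=0$ for $j>i+\dim Y$. The motivic cohomology groups on the
right have the following properties.
\begin{enumerate}
\item $H^{2j-i}(Y,\Z/m(j))$ is the higher Chow group $CH^j(Y,i;\Z/m)$. Its
elements are represented by cycles of codimension $j$ in $Y\times\mathbb A^i$.
\item The natural map $H^p(Y,\Z/m(j))\to H^p_{\et}(Y,\mu_m^{\otimes j})$ is
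injective for $p\le j+1$.
\end{enumerate}
\end{Thm}

\begin{Thm}[Benoist {\cite[Theorem 1.2]{Ben26}}]\label{benoist}
$H^p_{\et}(\operatorname{Spec}\O(\C^N),\Z/m)$ is $\Z/m$ for $p=0$ and vanishes
for $p>0$.
\end{Thm}

A \emph{continuum} is a compact connected set with more than one point. We need
two standard facts from general topology. If a closed connected set in $\C^r$
contains a point $z$ of an open ball without being contained in that ball, then
it contains a continuum in the closed ball joining $z$ to the boundary
(\emph{boundary bumping}). If all components of a locally compact Hausdorff
space are compact, then every compact subset lies in a compact open subset.

\section{Rapidly Oscillating Maps. Bounds for Multiplicities}
\label{sec:oscillating}

Let $k\ge1$ and let $S\subset\C^r$ be a closed analytic subset of dimension at
most $k$. For $i\ge0$ put $S_i=\{z\in S: i-1\le|z|\le i+1\}$. We use the
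Euclidean norm on $\C^r$ and the maximum norm on $\C^k$.

\begin{Prop}\label{light}
Given positive numbers $\delta_i$ and $M_i$, $i\geq 0$, there is a holomorphic
map $f:\C^r\to\C^k$ such that $\diam f(\Gamma)>M_i$ for every $i$ and every
continuum $\Gamma\subset S_i$ with $\diam\Gamma\ge\delta_i$.
\end{Prop}

\subsection{Sums of Exponentials}

The components of $f$ will be series of exponentials of polynomials in general
position.

\begin{Def}
A system of polynomial maps $g_j=(g_{j1},\dots,g_{jb}):\C^r\to\C^b$,
$1\le j\le k$, is \emph{generic} if, for all surjective $\R$-linear maps
$\Lambda_j:\C^b\to\R^2$, the map $(\Lambda_1g_1,\dots,\Lambda_kg_k)$ is
nonconstant on every continuum in $S$.
\end{Def}

\begin{Lem}\label{generic}
Let $L>2k+4kb$, and let $g_{ja}$ range over the polynomials of degree at most
$L_a$, where $L_a\ge L$. Then almost every system is generic.
\end{Lem}

\begin{proof}
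Write $S$ as a countable union of locally closed complex submanifolds of $\C^r$,
each with a global chart. If a system is not generic, then some fibre of some
$(\Lambda_jg_j)_j$ meets one of these manifolds in an uncountable real analytic
set. It therefore contains a regular real analytic arc $\gamma$, which we
parametrize by one of the real coordinates of the chart. The $L$-jet of such an
arc depends on at most $2k+(2k-1)L$ real parameters, and the $\Lambda_j$ depend
on $4kb$ parameters.

Fix these parameters. There is a complex affine function $\ell$ on $\C^r$ with
$\ell(\gamma(\tau))=\tau+O(\tau^2)$. Hence polynomials of degree at most $L$
realize all complex valued $L$-jets along $\gamma$. The vanishing at $0$ of the
derivatives of orders $1,\dots,L$ of all $\Lambda_jg_j\circ\gamma$ thus imposes
$2kL$ independent real linear conditions on the system. Since
$2kL>2k+(2k-1)L+4kb$, the union of these linear subspaces has measure zero.
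\end{proof}

\begin{Lem}\label{finite}
Let $(g_{ja})$ be generic and let $A\subset S$ be compact, with
$\max_a\re g_{ja}>0$ on $A$ for each $j$. Given $\delta,M>0$ there is $t^*$ such
that, for all $t_1,\dots,t_b\ge t^*$, the map $f$ with components
$f_j=\sum_a\exp(t_ag_{ja})$ satisfies $\diam f(\Gamma)>M$ for every continuum
$\Gamma\subset A$ with $\diam\Gamma\ge\delta$.
\end{Lem}

\begin{proof}
Otherwise there are counterexamples $\Gamma_\nu$, $t_a=t_a(\nu)$ with
$\min_at_a\to\infty$. We pass to subsequences freely. Thus we may assume that
$\Gamma_\nu$ converges in the Hausdorff metric to a continuum $\Gamma$.

By boundary bumping we may replace the $\Gamma_\nu$ by subcontinua so that the
new limit is a continuum lying in a prescribed neighbourhood of a prescribed
point of $\Gamma$. We call this \emph{shrinking}. After shrinking, a given
continuous function vanishes either everywhere or nowhere on $\Gamma$. We show
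that, for any $j$, shrinking makes $\Lambda_jg_j$ constant on $\Gamma$ for some
surjective $\Lambda_j$. Doing this for $j=1,\dots,k$ contradicts genericity.

Fix $j$. Put $x_a=\exp(t_ag_{ja})$ for $a\ge1$, and choose constants
$x_0=x_0(\nu)\ne0$ such that
\begin{equation}\label{sum}
|x_0+x_1+\dots+x_b|\le M+1\quad\text{on }\Gamma_\nu.
\end{equation}
By assumption $\max_a|x_a|\to\infty$ uniformly on $A$. We have
$\log|x_a|=\lambda_a(\re g_j)$, where $\lambda_0=\log|x_0|$ is constant and
$\lambda_a(\xi)=t_a\xi_a$ for $a\ge1$, $\xi\in\R^b$. For each triple of distinct
indices in $\{0,\dots,b\}$ the set
\[
\Pi_\nu=\{\lambda_a=\lambda_{a'}=\lambda_{a''}\}\subset\R^b
\]
is an affine subspace of codimension two. We may assume that it tends to
infinity or converges to an affine subspace $\Pi$ of codimension two. After
shrinking, $\re g_j(\Gamma)$ is contained in or disjoint from each such $\Pi$. If
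it is contained in one of them, the two equations of $\Pi$ give $\Lambda_j$.

Otherwise the distances from $\re g_j(\Gamma_\nu)$ to all the $\Pi_\nu$ are
bounded below for large $\nu$. If $\lambda_a,\lambda_{a'},\lambda_{a''}$ differ
by at most $\sigma$ at $\xi$, then moving two coordinates of $\xi$ shows that
$\dist(\xi,\Pi_\nu)\le2\sigma/\min_at_a$. Consequently the third largest of the
$|x_a|$, divided by the largest, tends to zero uniformly on $\Gamma_\nu$. (This
is void if $b=1$.) By \eqref{sum}, the quotient of the two largest terms tends
uniformly to $-1$. The pair $\{a,a'\}$ of their indices is therefore locally
constant, hence constant, on $\Gamma_\nu$, and we may take it independent of
$\nu$.

Set $t_0=0$ and $g_{j0}=0$. Up to a constant,
$t_ag_{ja}-t_{a'}g_{ja'}$ is a continuous logarithm of $x_a/x_{a'}$. Its
oscillation on the connected set $\Gamma_\nu$ therefore tends to zero. Divide by
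$t_a+t_{a'}$ and pass to the limit. We obtain a nonzero complex linear form
$\Lambda_j:\C^b\to\C=\R^2$ such that $\Lambda_jg_j$ is constant on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{light}]
For each $i\ge0$ choose a finite system $g^i=(g^i_{ja})$ of affine functions such
that, for every $j$,
\[
\max_a\re g^i_{ja}>0\ \text{ on }S_i,\qquad
\max_a\re g^i_{ja}<0\ \text{ on }\{|z|\le i-2\}.
\]
These conditions are open. Perturb the systems independently at random by small
polynomials of sufficiently high degree, depending on $i$. By Lemma
\ref{generic} we may assume that every concatenation $(g^i,g^{i+1},g^{i+2})$ is
generic. Put $f^i_j=\sum_a\exp(t_ig^i_{ja})$, with $t_i$ chosen inductively as
follows.

Suppose $t_0,\dots,t_{i-1}$ are known. Apply Lemma \ref{finite} to
$(g^i,g^{i+1},g^{i+2})$ on $S_i$, with $\delta=\delta_i$ and
\[
M=M_i+2+2\sup_{S_i}|f^0+\dots+f^{i-1}|.
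\]
Call the resulting threshold $t_i^*$. Choose $t_i\ge\max(t^*_0,\dots,t_i^*)$ so
large that $|f^i|\le2^{-i}$ on $\{|z|\le i-2\}$.

Then $f=\sum_if^i$ is entire. On $S_i$ the terms of index at least $i+3$ have sum
of norm at most $1$. The choice of $M$ gives the assertion.
\end{proof}

\subsection{A Uniform Bound for Multiplicities}

Let $(R,\m)$ be a noetherian local $\C$-algebra with residue field $\C$. The
\emph{colength} of an ideal $I$ is $\dim_\C R/I$. If
$\dim R/(I+\m^{l+1})\le l$, then $I+\m^j=I+\m^{j+1}$ for some $j\le l$, and
$\m^l\subset I$ by Nakayama's lemma. Hence
\begin{equation}\label{colength}
\dim R/I>l\iff\dim R/(I+\m^{l+1})>l .
\end{equation}
This is a closed rank condition on the $l$-jets of generators of $I$. The next
lemma is a uniform variant of Tougeron's argument that map germs are finite in
general \cite{Tou72}.

\begin{Lem}\label{tougeron}
Let $V$ be an affine algebraic set of dimension at most $k$, and let $e,D,C$ be
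positive integers. There is an integer $l$ with the following property. Let
$v\in V$, let $R$ be the completed local ring of $V$ at $v$, and let
$P_1,\dots,P_k\in R[\xi]$ have degree at most $D$. Assume that the coefficients
of each $P_j$ generate an ideal of colength at most $e$. Then the algebraic set
\[
W_l=\{a\in(R/\m^{l+1})^k:\ \dim R/(P_1(a_1),\dots,P_k(a_k))>l\}
\]
is empty or has codimension greater than $C$.
\end{Lem}

\begin{proof}
Let $c_l$ be the codimension of $W_l$, with $c_l=\infty$ if $W_l$ is empty. Since
$W_{l+1}$ lies in the preimage of $W_l$, the sequence $c_l$ is nondecreasing. We
first show that $c_l\to\infty$ for fixed data $(v,P_1,\dots,P_k)$.

Otherwise $c_l$ is eventually a finite constant. Then each top dimensional
component of $W_{l+1}$ is the full preimage of one of $W_l$, and the number of
these components stabilizes. Thus, for some $l_0$, there is an $l_0$-jet all of
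whose extensions $a\in R^k$ give ideals of infinite colength.

We modify such an extension one entry at a time. Suppose that the ideal
$(P_1(a_1),\dots,P_{j-1}(a_{j-1}))$ has infinite colength. Its minimal primes
differ from $\m$, so there is $w\in\m^{l_0+1}$ outside all of them. Modulo each
of these primes, $P_j$ is a nonzero polynomial over a domain. Hence
$P_j(a_j+\tau w)$ avoids all of them for all but finitely many $\tau\in\C$, and
adjoining it lowers the dimension of the quotient. After at most $k$ steps the
colength is finite, a contradiction.

For uniformity, embed $V$ in an affine space and describe the data by $v$ and by
the Taylor coefficients at $v$ of power series representing the coefficients of
the $P_j$. These are countably many complex variables. By \eqref{colength} and
Chevalley's theorem, the hypotheses of the lemma and each inequality $c_l\le C$
are constructible conditions on finitely many of them. If the lemma fails, any
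finitely many of these conditions have a common solution. Then all of them have
a common solution in an ultrapower of $\C$. The conditions are defined over a
countable subfield $k_0\subset\C$, and the extension of $k_0$ generated by the
solution embeds into $\C$ over $k_0$. This gives data with $c_l\le C$ for all
$l$, which we have excluded.
\end{proof}

\section{Extension of Finite Holomorphic Maps}\label{sec:extension}

This section contains the analytic core of the paper. The \emph{length} of a
fibre of a finite map is the dimension of its algebra of functions, with the
possibly nonreduced structure.

\begin{Thm}\label{extension}
Let $n=k+2\ge3$. Let $S\subset\C^r$ be a closed analytic set which is locally
biholomorphic to open subsets of one affine algebraic set $V$ of dimension at
most $k$. Let $\pi:S\to\C^n$ be a proper holomorphic map whose fibres have length
at most $e$. Denote the points of $S\times\C^2$ by $(z,w)$, $w=(w_0,w_1)$. Then
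there are a holomorphic map $\varphi:S\times\C^2\to\C^n$, a function
$u\in\O(S\times\C^2)$ and an integer $l$ such that:
\begin{enumerate}
\item $\varphi(z,0)=\pi(z)$;
\item at every $x\in S\times\C^2$ the components of $\varphi-\varphi(x)$ generate
an ideal containing $\m_x^l$;
\item the restriction of $\varphi$ to $T=\{w_0+uw_1=0\}$ is proper, and each of
its fibres has at most $n+e$ points.
\end{enumerate}
\end{Thm}

The construction follows the pattern by which Bishop \cite{Bis61} and Narasimhan
\cite{Nar60} obtain proper maps. First the components of the sublevel sets are
made compact, and then the unwanted components are removed by Runge
approximation. Here $\varphi$ is prescribed on $S\times\{0\}$, and we need the
unwanted components to be small. Proposition \ref{light} provides this.

\subsection{Construction of the Map}\label{ss:map}

After a translation we may assume $0\notin\pi(S)$. Identify $\C^n$ with the space
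of binary forms of degree $k+1$ in $(\zeta_0,\zeta_1)$. For a nonzero form $P$
let $\rho(P)\subset\PP^1$ be its set of roots. It depends continuously on $P$ in
the Hausdorff metric associated with the spherical metric. Write the Weierstrass
function of the lattice $\Z+\sqrt{-1}\,\Z$ as $\wp=[\wp_0:\wp_1]$, where
$\wp_0,\wp_1$ are entire and have no common zero.

Fix $\varepsilon>0$ so small that, for every set $\Sigma\subset\PP^1$ of at most
$k+1$ points,
\begin{itemize}
\item[(a)] there is $a\in\C$ with $\dist([1:a],\Sigma)\ge2\varepsilon$;
\item[(b)] all connected subsets of
$\{\xi\in\C:\dist(\wp(\xi),\Sigma)\le2\varepsilon\}$ have diameter at most $1$.
\end{itemize}
To see that (b) can be achieved, take $\eta<1/(16(k+1))$. Since $\wp$ has degree
two on the compact torus, for small $\varepsilon$ the set in (b) is covered by
the lattice translates of $2k+2$ discs of radius $\eta$. At most one translate of
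each meets a given disc of radius $1/4$. These translates cannot cover points at
all distances in $[0,1/4]$ from its centre, and (b) follows.

By compactness, $|P(\zeta)|$ is bounded below by a positive constant when
$|P|=|\zeta|=1$ and $\dist([\zeta],\rho(P))\ge\varepsilon$. Hence there is
$\theta>0$ such that
\begin{equation}\label{angle}
|P+P'|\ge\theta|P|
\end{equation}
whenever the form $P'$ vanishes at a point at distance at least $\varepsilon$
from $\rho(P)$.

For a holomorphic map $f:\C^r\to\C^k$ define
\begin{align*}
Q(z)&=\prod_{j=1}^k\bigl(\wp_0(f_j(z))\,\zeta_1-\wp_1(f_j(z))\,\zeta_0\bigr),\\
\varphi(z,w)&=\pi(z)+Q(z)\cdot(w_0\zeta_0+w_1\zeta_1),\\
B&=\{z\in S:\ \dist(\wp(f_j(z)),\rho(\pi(z)))\le\varepsilon\text{ for all }j\}.
\end{align*}
The form $Q(z)$ is never zero, and $B$ is closed. Property (1) holds for every
$f$.

\begin{Lem}\label{choice}
The map $f$ can be chosen so that property \textup{(2)} holds and every component
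$B'$ of $B$ is compact and admits an $a\in\C$ with
$\dist([1:a],\rho(\pi(z)))\ge\varepsilon$ for all $z\in B'$.
\end{Lem}

\begin{proof}
Take $l$ from Lemma \ref{tougeron}, with $D=2(k+1)$ and $C=2n$. Let $\mathcal P$
be the space of polynomial maps $\C^r\to\C^k$ of degree at most $l$, with some
norm. Choose $0<\delta_i\le1/2$ so that $\rho(\pi(z'))$ lies in the
$\varepsilon$-neighbourhood of $\rho(\pi(z))$ whenever $z,z'\in S_i$ and
$|z-z'|\le\delta_i$. Let $f^0$ be given by Proposition \ref{light}, with
\[
M_i=1+2\sup\{|p(z)|:\ p\in\mathcal P,\ \|p\|\le1,\ |z|\le i+1\}.
\]
We shall take $f=f^0+p$ with $\|p\|\le1$.

Every such $f$ has the required property concerning $B$. Indeed, let $z\in B$ and
choose $i$ with $\bigl||z|-i\bigr|\le1/2$. If the component $B'$ of $z$ left the
open ball of radius $\delta_i$ about $z$, it would contain a continuum
$\Gamma\subset S_i$ in the closed ball, with $\diam\Gamma\ge\delta_i$. Each
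$\wp(f_j(\Gamma))$ would lie within $2\varepsilon$ of $\rho(\pi(z))$. By (b) we
would get $\diam f(\Gamma)\le1$, contrary to the choice of $f^0$. So $B'$ lies in
that ball, and (a), applied to $\rho(\pi(z))$, provides $a$.

To obtain (2), evaluate forms at the roots of $Q$. For $y\in\C^n$ put
\[
G_j=(\pi-y)\bigl(\wp_0(f_j),\wp_1(f_j)\bigr)\in\O(S),\qquad 1\le j\le k.
\]
By \eqref{colength}, the triples $(z,y,p)$ for which $(G_1,\dots,G_k)$ has
colength greater than $l$ in $\O_{S,z}$ form an analytic subset $\mathcal W$ of
$S\times\C^n\times\mathcal P$.

Fix $(z,y)$. Locally on $\C$, the pair $(\wp_0,\wp_1)$ is a unit times
$\sigma(1,\kappa^s)$, where $\sigma\in\mathrm{GL}_2(\C)$, $\kappa$ is a local
coordinate and $s\in\{1,2\}$. Thus, locally in $p$, the germ of $G_j$ at $z$ is a
unit times $P_j(\kappa\circ f_j)$, where
\[
P_j(\xi)=(\pi-y)(\sigma(1,\xi^s))
\]
and $\sigma,\kappa,s$ depend on $j$. The coefficients of $P_j$ generate the same
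ideal as the components of $\pi-y$, and this ideal has colength at most $e$. The
map sending $p$ to the $l$-jets at $z$ of the $\kappa\circ f_j$ is a submersion.
By Lemma \ref{tougeron}, the fibre of $\mathcal W$ over $(z,y)$ has codimension
greater than $2n\ge\dim(S\times\C^n)$. Hence $\dim\mathcal W<\dim\mathcal P$, and
we can choose $p$ in the unit ball outside the projection of $\mathcal W$.

Now let $x=(z,w)$ and $y=\varphi(x)$, and let $J\subset\O_{S\times\C^2,x}$ be the
ideal generated by $\varphi-y$. It contains the $G_j$. Multiplication of linear
forms by $Q$ has a holomorphic left inverse near $z$, so $w_0$ and $w_1$ are
congruent modulo $J$ to functions on $S$. Therefore $\O_{S\times\C^2,x}/J$ is a
quotient of $\O_{S,z}/(G_1,\dots,G_k)$. Its dimension is at most $l$, which gives
(2).
\end{proof}

\subsection{Application of the Oka--Weil Theorem}

\begin{proof}[Proof of Theorem \ref{extension}]
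Take $f$ from Lemma \ref{choice}. It remains to find $u$. For integers $\nu\ge1$
put
\[
D_\nu=\{|\varphi|\le\nu\}\subset S\times\C^2,\qquad
C_\nu=\{\theta|\pi|\le\nu\}\subset S .
\]
The set $C_\nu$ is compact. The projection $D_\nu\to S$ is proper, because $Q$
never vanishes. By \eqref{angle} its image lies in $C_\nu\cup B$. Being
semianalytic, $D_\nu$ is locally connected, so its components are relatively
open.

Let $A_\nu$ be the union of the components of $D_\nu$ that meet
$C_\nu\times\C^2$. This set is compact. Indeed, $B$ has compact components, so
$B\cap C_\nu$ lies in a compact relatively open set $B_0\subset B$. Then
$C_\nu\cup B_0$ is compact and relatively open in $C_\nu\cup B$, and so it
contains the projection of $A_\nu$. The sets $A_\nu$ increase, and every compact
subset of $S\times\C^2$ lies in one of them.

The set $A_{\nu+1}\cap D_\nu$ is compact and relatively open in $D_\nu$. It is
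holomorphically convex: its hull lies in $D_\nu$, so it is open and closed in its
hull, and the Oka--Weil theorem forces equality. It is the disjoint union of
$A_\nu$ and a finite union $L_\nu$ of other components $\Gamma$ of $D_\nu$. Each
such $\Gamma$ projects into a component of $B$. Let $a_\Gamma$ be the number
attached to that component by Lemma \ref{choice}. On $\Gamma$ we have
$|\varphi|\le\nu<\theta|\pi|$. By \eqref{angle}, the form
$w_0\zeta_0+w_1\zeta_1$ cannot vanish at $[1:a_\Gamma]$ there. In other words,
\begin{equation}\label{omit}
w_0+a_\Gamma w_1\ne0\quad\text{on }\Gamma .
\end{equation}

Let $\Xi$ be the space of $(n+1)$-tuples of distinct points of $\{w_1\ne0\}$
having the same image under $\varphi$. By (2) the fibres of $\varphi$ are
discrete, so $\dim\Xi\le n$. Say that $u$ \emph{avoids} a tuple if $w_0+uw_1$ is
nonzero at one of its points at least. Polynomials of degree at most $n$ on
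$\C^r\times\C^2$ interpolate arbitrary values at $n+1$ points. For given $u$, the
polynomials $p$ of this kind for which $u+p$ fails to avoid a given tuple
therefore form an affine subspace of codimension $n+1$. So for almost every $p$
the function $u+p$ avoids all of $\Xi$. Write $\Xi$ as an increasing union of
compact sets $\Xi_\nu\subset A_\nu^{n+1}$.

Start with $u_1=0$. Given $u_\nu$, use the Oka--Weil theorem to find
$u_{\nu+1}\in\O(S\times\C^2)$ close to $u_\nu$ on $A_\nu$ and close to $a_\Gamma$
on each $\Gamma\subset L_\nu$. By \eqref{omit} and a small polynomial
perturbation, we can arrange that $w_0+u_{\nu+1}w_1$ has no zero on $L_\nu$ and
that $u_{\nu+1}$ avoids $\Xi_{\nu+1}$. Both properties persist under small uniform
perturbations on $A_{\nu+1}$. If the approximations are close enough, the $u_\nu$
converge to a function $u$ which avoids all of $\Xi$ and for which $T$ misses
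every $L_\nu$.

A point of $D_\nu\setminus A_\nu$ lies in $A_{\mu+1}\setminus A_\mu$ for some
$\mu\ge\nu$, hence in $L_\mu$. So $T\cap D_\nu\subset A_\nu$, and $\varphi|_T$ is
proper. A fibre of $\varphi|_T$ has at most $n$ points with $w_1\ne0$. Its other
points have $w=0$, and there are at most $e$ of them.
\end{proof}

\section{Vanishing of Classes Supported in Codimension Two}
\label{sec:vanishing}

A holomorphic map $h:\C^N\to Y$ to an affine variety is the same as a
$\C$-algebra homomorphism $\C[Y]\to\O(\C^N)$. We write $h^*$ for the induced map
on $K$-theory. In this section $K_i$ may have integral or finite coefficients.

\begin{Thm}\label{vanishing}
Let $Y$ be a smooth connected affine variety, $Z\subset Y$ a closed algebraic
subset of codimension at least two, and $h:\C^N\to Y$ a holomorphic map. If
$\beta\in K_i(Y)$ vanishes on $Y\setminus Z$, then $h^*\beta=0$ in
$K_i(\O(\C^N))$.
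\end{Thm}

\subsection{Moving the Support}\label{ss:moving}

The set $h^{-1}(Z)$ may have the wrong dimension and unbounded multiplicities. We
repair this by a residual intersection, in the spirit of Chow's moving lemma.

We may assume $Z\ne\emptyset$. We may also assume that the tangent bundle of $Y$
is trivial. For this, replace $Y$ by the total space of a bundle whose sum with
$TY$ is trivial, pull back $Z$ and $\beta$, and compose $h$ with the zero
section.

Let $d=\dim Y\ge2$, embed $Y$ in $\C^b$, and denote the points of $Y\times Y$ by
$(y,z)$. Let $I$ be the ideal of the diagonal. Choose polynomials
$\omega_1,\dots,\omega_d$ in $(y,z)$ which represent elements of $I$ forming a
basis of $I/I^2$. Choose linear forms $\ell_1,\dots,\ell_d$ with no common zero
on $\overline Y\setminus Y$, where $\overline Y$ is the projective closure. Let
$D>2$ exceed the degrees of the $\omega_j$. For $s=(s_{ja})\in\C^{db}$ put
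\[
F_j(y,s,z)=\omega_j(y,z)+\ell_j(z-y)^D+\sum_{a=1}^bs_{ja}(z_a-y_a)^2 .
\]
Let $Y_1=Y\times\C^{db}$, with coordinates $(y,s)$. Since
$F_j\equiv\omega_j$ modulo $I^2$, the $F_j$ generate the ideal of $\{z=y\}$ near
that set. The subscheme $\{F_1=\dots=F_d=0\}$ of $Y_1\times Y$ is therefore the
disjoint union of $\{z=y\}\cong Y_1$ and a closed subscheme
$R\subset\{z\ne y\}$. Let $p$ and $q$ denote the projections to $Y_1$ and to the
last factor $Y$.

\begin{Lem}\label{moving}
The map $p:R\to Y_1$ is finite and flat, and the projection $R\to Y\times Y$ is
smooth. The pullback of $\beta$ to $Y_1$ equals $-p_*q^*\beta$.
\end{Lem}

\begin{proof}
Where $z\ne y$, the equation $F_j=0$ is affine in $(s_{j1},\dots,s_{jb})$ with
nonzero linear part. So $R$ is a bundle of affine spaces over the complement of
the diagonal, which proves smoothness.

Choose $\gamma\in\C^d$ outside the image of $Z$ under
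$(\ell_1^D,\dots,\ell_d^D)$. Define $W\subset Y_1\times\mathbb A^1\times Y$ by
\[
\tau F_j+(1-\tau)(\ell_j(z)^D-\gamma_j)=0,\qquad 1\le j\le d .
\]
The parts of highest degree in $z$ are the $\ell_j(z)^D$. Hence $W$ is closed in
$Y_1\times\mathbb A^1\times\overline Y$. It is thus proper and affine, hence
finite, over $Y_1\times\mathbb A^1$. It is flat, being cut out with finite fibres
by $d$ equations in a smooth family of relative dimension $d$. In particular $R$
is finite and flat over $Y_1$.

Pull $\beta$ back to $W$ and push it forward to $Y_1\times\mathbb A^1$. By
homotopy invariance, the restrictions to $\tau=0$ and $\tau=1$ agree. The first
is zero, because $W_{\tau=0}$ projects into $Y\setminus Z$. The second is the sum
of the pullback of $\beta$ to $Y_1$ and $p_*q^*\beta$.
\end{proof}

Put $n=N+db$ and $H=h\times\mathrm{id}:\C^n\to Y_1$. Consider the analytic fibre
product
\[
\Omega=\C^n\times_{Y_1}R\subset\C^n\times\C^b,
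\]
with projections again denoted by $p$ and $q$. By base change,
$p:\Omega\to\C^n$ is finite and flat of some degree $e$, and
$\Omega\to\C^N\times Y$ is a submersion. Thus $\Omega$ is a Stein manifold of
dimension $n$, and $q:\Omega\to Y$ is a submersion. The set $S=q^{-1}(Z)$ is
locally biholomorphic to open subsets of $V=Z\times\C^{n-d}$, and
$\dim V\le n-2$. Hence $\pi=p|_S$ satisfies the hypotheses of Theorem
\ref{extension}.

\subsection{Application of the Additivity Theorem}

The uniform bounds in Theorem \ref{extension} are used through the following
standard criterion.

\begin{Lem}\label{perfect}
Let $\mathcal E$ be a coherent sheaf on $\C^n$ such that the total dimension of
$\Tor_*^{\O_y}(\mathcal E_y,\C)$ is bounded independently of $y$. Then
$\Gamma(\C^n,\mathcal E)$ belongs to $\HH(\O(\C^n))$.
\end{Lem}

\begin{proof}
The stalks have a bounded number of generators. By Cartan's Theorem B, finitely
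many sections generate $\mathcal E$ along a discrete set meeting every
irreducible component of its support. The quotient by these sections has support
of smaller dimension. By induction there is a surjection $\O^a\to\mathcal E$, and
its kernel again satisfies the hypothesis. After $n$ such steps the kernel is
locally free, by the syzygy theorem. It is a quotient of some $\O^{a'}$, and
therefore a direct summand by Theorem B. Now take global sections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
We keep the notation of Subsection \ref{ss:moving}. By Lemma \ref{moving} and
restriction to $s=0$, it suffices to prove $H^*p_*q^*\beta=0$.

For a finitely generated $\C[Y]$-module $M$, put $\Theta(M)=\Gamma(\Omega,q^*M)$,
regarded as an $\O(\C^n)$-module through $p$. This functor is exact, since $q$ is
flat and $\Omega$ is Stein. On projective modules it is $H^*p_*q^*$. Since $Y$ is
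smooth, $\Theta$ takes values in $\HH(\O(\C^n))$. By resolution and localization
it suffices to show that the restriction of $\Theta$ to finitely generated
$\C[Z]$-modules induces zero on $K$-theory.

Take $\varphi,u,l$ from Theorem \ref{extension}, put $g=w_0+uw_1$, and give $T$
the complex structure defined by $g$. For a finitely generated $\C[Z]$-module
$M$, let $\F$ be its pullback to $\Omega\times\C^2$. This is a coherent sheaf on
$S\times\C^2$. Put $\G=\F/g\F$.

On each plane $\{z\}\times\C^2$ the function $g$ is not identically zero, since
it equals $w_0$ for $w_1=0$. By the local criterion of flatness, multiplication
by $g$ on $\O_{S\times\C^2}$ is injective and its cokernel is flat over $S$.
Hence $g$ is injective on $\F$, and $M\mapsto\G$ is exact. We also have a natural
exact sequence
\begin{equation}\label{swindle}
0\longrightarrow\G\xrightarrow{\ w_1\ }\G\longrightarrow q^*M\longrightarrow0,
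\end{equation}
with the last sheaf placed on $S\times\{0\}$. Indeed, along $S\times\{0\}$ the
sequence $(w_1,g)$ is $\F$-regular because $g\equiv w_0$ modulo $w_1$, and so
$(g,w_1)$ is $\F$-regular too. At the other points of $T$ the function $w_1$ is a
unit.

Let $\Phi(M)=\Gamma(T,\G)$, regarded as an $\O(\C^n)$-module through $\varphi$.
We claim that $\Phi(M)\in\HH(\O(\C^n))$. Since $\varphi|_T$ is finite,
$\varphi_*\G$ is coherent. In terms of Koszul homology,
\[
\Tor_*^{\O_y}((\varphi_*\G)_y,\C)
=\bigoplus_{x\in T,\ \varphi(x)=y}H_*(\varphi-y,\,g;\ \F_x).
\]
There are at most $n+e$ summands. Let $t_1,\dots,t_{n+2}$ be coordinates on
$\Omega\times\C^2$ centred at $x$, and write $t^l=(t_1^l,\dots,t_{n+2}^l)$. On
$S\times\C^2$ these powers lie in the ideal generated by $\varphi-y$. Adjoining
an element to a Koszul complex at most doubles the total dimension of the
homology. It exactly doubles it if the element lies in the ideal generated by the
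others. Therefore
\begin{align*}
\dim H_*(\varphi-y,g;\F_x)&\le\dim H_*(\varphi-y,g,t^l;\F_x)\\
&\le2^{n+1}\dim H_*(t^l;\F_x)\le2^{n+1}\,l^{\,n+2}\,r(M).
\end{align*}
Here $r(M)$ is the sum of the ranks in a finite projective resolution of $M$ over
$\C[Y]$. For the last inequality, note that $H_*(t^l;\F_x)$ is computed by
tensoring the pullback of that resolution with $\O_{\Omega\times\C^2,x}/(t^l)$.
Lemma \ref{perfect} now proves the claim.

Since $\varphi(z,0)=\pi(z)$, taking sections in \eqref{swindle} gives an exact
sequence $0\to\Phi\to\Phi\to\Theta\to0$ of exact functors from finitely generated
$\C[Z]$-modules to $\HH(\O(\C^n))$. By additivity, $\Theta_*=0$ on their
$K$-theory.
\end{proof}

\section{Comparison of Algebraic and Topological $K$-Theory}
\label{sec:comparison}

\subsection{Entire Functions}

\begin{Thm}\label{entire}
$\widetilde K_i(\O(\C^N);\Z/m)=0$ for all $N$ and all $i,m\ge1$.
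\end{Thm}

\begin{proof}
We use the familiar device of replacing a ring by a henselization of a polynomial
ring. Choose a surjection onto $\O(\C^N)$ from a polynomial $\C$-algebra in
infinitely many variables, and let $P$ be the henselization along the kernel.
Then $P$ is a filtered colimit of coordinate rings of smooth affine varieties
$Y_\lambda$. Evaluation at $0\in\C^N$ gives them compatible base points. Reduced
groups are natural direct summands, so the exact sequences and injections of
Theorem \ref{motivic} apply to them.

By Theorems \ref{gabber} and \ref{benoist}, and the continuity of \'etale
cohomology, $\varinjlim\widetilde H^p_{\et}(Y_\lambda,\Z/m)=0$ for all $p$.
Theorem \ref{motivic}(2) gives
\begin{equation}\label{range}
\varinjlim\widetilde H^{2j-i}(Y_\lambda,\Z/m(j))=0\qquad\text{for }j\le i+1 .
\end{equation}
Let $\alpha\in\widetilde K_i(\O(\C^N);\Z/m)$. By Theorem \ref{gabber} it lifts to
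$\varinjlim\widetilde K_i(Y_\lambda;\Z/m)$. By \eqref{range} it lifts further,
one step at a time, to $\varinjlim\pi_iF^{i+2}(Y_\lambda)$. Thus
$\alpha=h^*\beta$, where $h:\C^N\to Y$ is a holomorphic map to a smooth affine
variety and $\beta$ comes from $\pi_iF^{i+2}(Y)$. We replace $Y$ by the component
containing the image of $h$.

For $j\ge i+2$ and $U\subset Y$ open, a cycle of codimension $j$ in
$U\times\mathbb A^i$ projects into a closed subset of $U$ of codimension at least
two. By Theorem \ref{motivic}(1), a class in $\pi_iF^j(U)$ therefore lifts to
$F^{j+1}$ after such a subset has been removed. After finitely many steps
$j>i+\dim Y$. So $\beta$ vanishes outside a closed subset of codimension at least
two, and Theorem \ref{vanishing} gives $\alpha=0$.
\end{proof}

\subsection{Stein Spaces}

We first reduce to closed analytic subsets of affine spaces. By \cite{Nar60}, a
Stein space $X$ has a proper injective holomorphic map to some $\C^N$. Adjoin any
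finite set of further functions to this map. The image $X'$ of the enlarged map
is a closed analytic set, and $X\to X'$ is a homeomorphism. The ring $\O(X)$ is
the directed union of the rings $\O(X')$. Hence Theorem \ref{main} in a given
degree follows from the case of closed analytic sets $X\subset\C^N$.

For such a set $X\ne\emptyset$, let $\widehat X$ be the analytic spectrum of the
coherent sheaf of algebras $\O_{\C^N}\times_{\O_X}\O_{\C^N}$. It is reduced and
finite over $\C^N$. So it is a Stein space of dimension $N$, with
\[
\O(\widehat X)=\O(\C^N)\times_{\O(X)}\O(\C^N).
\]
Topologically it consists of two copies of $\C^N$ glued along $X$. The pair
$(\C^N,X)$ can be triangulated, so this is a homotopy pushout, and $\widehat X$
has the homotopy type of the suspension of $X$. Let $\mathbf P$ be the homotopy
pullback $K(\O(\C^N))\times_{K(\O(X))}K(\O(\C^N))$. By naturality, the comparison
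map for $\widehat X$ factors as
\begin{equation}\label{factor}
K(\O(\widehat X))\longrightarrow\mathbf P\longrightarrow\KU^{\widehat X},
\end{equation}
and the second arrow respects the Mayer--Vietoris sequences.

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $i$, for all Stein spaces at once. We have
$K_1(\O(X))=\O(X)^*\oplus SK_1(\O(X))$ and $\KU^{-1}(X)=H^1(X;\Z)\oplus[X,SU]$.
The map $\O(X)^*\to H^1(X;\Z)$ is onto, with divisible kernel $\exp\O(X)$. By
Theorem \ref{low}, $c$ is an isomorphism on $K_1/m$ and on $K_0[m]$. The case
$i=1$ follows from \eqref{uct}.

Let $i\ge2$ and $X\subset\C^N$, and choose a base point in $X$. By Theorem
\ref{suslin} it suffices to consider reduced groups. Theorem \ref{weibel} and
\eqref{factor} give a commutative square
\[
\begin{array}{ccc}
\widetilde K_i(\O(X);\Z/m)&\xrightarrow{\ \partial\ }&
\widetilde K_{i-1}(\O(\widehat X);\Z/m)\\[3pt]
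\downarrow&&\downarrow\\[3pt]
\widetilde{\KU}{}^{-i}(X;\Z/m)&\xrightarrow{\ \partial\ }&
\widetilde{\KU}{}^{-i+1}(\widehat X;\Z/m).
\end{array}
\]
The upper arrow is bijective by Theorem \ref{entire} in degrees $i$ and $i-1$.
The lower arrow is bijective because $\C^N$ is contractible. The right arrow is
bijective by induction. Hence so is the left arrow.
\end{proof}

\subsection{Relations and Homology of Automorphism Groups}

\begin{proof}[Proof of Corollary \ref{integral}]
Let $\mathbf F$ be the fibre of the map from $K(\O(X))$ to the connective cover
of $\KU^X$. By Theorems \ref{main} and \ref{low}, $\mathbf F/m$ is contractible
for every $m$. So its homotopy groups $V_i$ are $\Q$-vector spaces, and the exact
sequence
\[
V_i\to K_i(\O(X))\to\KU^{-i}(X)\to V_{i-1}
\]
proves (1). If $X$ is contractible, then $\widetilde K_i(\O(X);\Z/m)=0$ for all
$i,m\ge1$, and \eqref{uct} gives (3).

For (2), note that $K_2(\C)$ is divisible, so it maps to zero in $\pi_2\KU=\Z$.
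Hence $c$ maps $K_2(\O(X))$ into
$\widetilde{\KU}{}^{-2}(X)\cong\widetilde{\KU}{}^0(X)$. The kernel is divisible,
hence a direct summand, and only surjectivity remains. We may assume
$X\subset\C^N$.

Let $\xi\in\widetilde{\KU}{}^{-2}(X)$. Since $X$ is connected,
$H^1(\widehat X;\Z)=0$. By Theorem \ref{low}, the class
$\partial\xi\in\KU^{-1}(\widehat X)$ comes from some
$\gamma\in SK_1(\O(\widehat X))$. Since $SK_1(\O(\C^N))=0$, the image of $\gamma$
in $\pi_1\mathbf P$ is $\partial\alpha$ for some $\alpha\in K_2(\O(X))$. Then
$\partial c(\alpha)=\partial\xi$. The topological boundary map is injective on
reduced classes, so $c(\alpha)=\xi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{homology}]
The map $c$ is bijective on $K_0$ and surjective on $K_1$, so $V_0=0$. Thus
$\Omega^\infty\mathbf F$ is a connected infinite loop space whose homotopy groups
are $\Q$-vector spaces, and it has the $\Z/m$-homology of a point. By the Serre
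spectral sequence, the lower arrow in
\[
\begin{array}{ccc}
B\Aut(E)&\longrightarrow&\Map_E(X,BU(r))\\[3pt]
\downarrow&&\downarrow\\[3pt]
\Omega^\infty_{[E]}K(\O(X))&\longrightarrow&\Map_E(X,BU)
\end{array}
\]
is a $\Z/m$-homology equivalence. Here the lower left space is the component of
$[E]$. It remains to check that the vertical arrows are isomorphisms on homology
in degrees at most $j$.

The space $X$ has the homotopy type of a CW complex of dimension at most $d$
\cite{Ham83}. Hence the right arrow is $(2r+1-d)$-connected, which suffices. For
the same reason, and by Grauert's theorem, $E$ has a trivial holomorphic summand
of rank $r-\lfloor d/2\rfloor$.

By the group completion theorem, the lower left space has the homology of
$\varinjlim_a\Aut(E\oplus\O^a)$. If a module $M$ over a ring $A$ of Bass stable
rank $s$ has a free summand of rank $t$, then $\Aut(M)\to\Aut(M\oplus A)$ is an
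isomorphism on integral homology in degrees at most $(t-s-1)/2$
\cite[Theorem A]{Fri17}. For $A=\O(X)$ we have $s=\lfloor d/2\rfloor+1$
\cite{Bru19}. Since $r\ge2j+d+2$, this range includes $j$ at every stage of the
colimit.
\end{proof}

\begin{Rem}
These results are stable, and they do not contain the rank $2$ theorem of
\cite{IoK23}. For $X$ a point, removing the restriction on the rank in Corollary
\ref{homology} amounts to the Friedlander--Milnor conjecture for
$\mathrm{GL}_r(\C)$, about which our method says nothing. For $i\ge3$ we have
shown that the image of $K_i(\O(X))$ in $\KU^{-i}(X)$ is determined by its
rational span, but we have not computed that span.
\end{Rem}

\end{document}
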